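\documentclass[11pt]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title[Persistence of the Lyapunov spectrum]{Persistence of the Lyapunov spectrum under random smooth perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Lyapunov exponents of an arbitrary conservative $C^2$ diffeomorphism survive composition with a small random $C^\infty$ diffeomorphism, drawn once and then kept fixed. No domination, bunching or ergodicity is assumed. It follows that positive metric entropy is not Haar null in any open set of conservative $C^\infty$ diffeomorphisms in which it occurs. We also show that most perturbations of size $e^{-K}$ of the standard map with large parameter $K$ have metric entropy $(1+o(1))\log K$. The proof bounds the recurrence of expanding orbits and derives from this a rate of convergence for finite-time exponents which is uniform in the map.
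\end{abstract}

\maketitle

\section{Introduction}

Given a smooth conservative system, one wants to know whether its Lyapunov exponents are nonzero, whether they are distinct, and whether the answers stay the same for nearby systems. This paper concerns the last question, for diffeomorphisms with no uniform hyperbolicity of any kind.

Over a hyperbolic base, the criteria of Bonatti--Viana \cite{BV} and Avila--Viana \cite{AV} reduce simplicity of the spectrum to open conditions on a periodic and a homoclinic orbit. With them Mitsutani \cite{Mi} obtained open and dense sets with simple spectrum in several classes of bunched Anosov flows, and Marin, Obata and Poletti \cite{MOP} obtained open sets of partially hyperbolic examples. All these systems have a dominated splitting. In its absence, a $C^1$-small volume-preserving perturbation can make every exponent vanish \cite{Bo,ACW}. In the $C^\infty$ topology, Berger and Turaev \cite{BT} created positive metric entropy near any area-preserving map with an elliptic periodic point. Their examples, like those of Dolgopyat and Pesin \cite{DP}, are finely tuned, and the constructions do not control nearby maps. The abundance of such behavior is a problem going back to Pesin; see \cite{X2} for a recent discussion which singles out persistence under $C^r$-small perturbations. Exponents can be estimated when fresh noise is added at every iterate \cite{BXY}, but the system is then a Markov chain and no longer a diffeomorphism.

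Here the perturbation is drawn only once. Let $M$ be a closed manifold of dimension $d\ge2$ with a volume form or a symplectic form. Let $m$ be the normalized volume and $\cD^k$ the group of $C^k$ diffeomorphisms preserving the form. Fix an integer $r\geq2$. For each large integer $T$ we construct in Section \ref{sec:prel} a random element $h_\omega\in\cD^\infty$ at $C^r$-distance at most $e^{-T}$ from the identity. It is a composition of independent bumps of all radii $e^{-j}$, $j\ge T$, and its law does not depend on the map to be perturbed. We put
\[ f_\omega=h_\omega\circ f. \]

Write $\lambda_1(f,x)\ge\dots\ge\lambda_d(f,x)$ for the Lyapunov exponents and $h_m(f)$ for the metric entropy. Let $P(f)$ be the set where $\lambda_1>0$, and $S(f)$ the set where the spectrum is simple. A perturbation may merge ergodic components, so we also need the conditional expectation $E_g$ onto the $g$-invariant functions in $L^1(m)$.

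\begin{theorem}[Persistence]\label{pers}
For every $f\in\cD^2$ and every $i$,
\[ \lim_{T\to\infty}\E\int\big|\lambda_i(f_\omega,\cdot)-E_{f_\omega}\lambda_i(f,\cdot)\big|\,dm=0. \]
Moreover, the following limits hold in probability:
\begin{enumerate}
\item[(a)] $\int\lambda_i(f_\omega,\cdot)\,dm\to\int\lambda_i(f,\cdot)\,dm$;
\item[(b)] $m(P(f)\setminus P(f_\omega))\to0$ and $m(S(f)\setminus S(f_\omega))\to0$;
\item[(c)] $h_m(f_\omega)\to h_m(f)$, if the form is symplectic or $f$ is ergodic.
\end{enumerate}
\end{theorem}

The next statement does not refer to our random model. A Borel subset $\mathcal Z$ of the Polish group $\cD^k$ is \emph{Haar null} (or \emph{shy}) if some Borel probability measure vanishes on all its two-sided translates. This is the usual substitute for measure zero in infinite dimension; compare \cite{Ch,HSY}.

\begin{theorem}[Abundance]\label{abund}
Let $2\le k\le\infty$, let $\mathcal U\subseteq\cD^k$ be open, $f\in\mathcal U$ and $\eta>0$. The set of $g\in\mathcal U$ with $m(P(f)\setminus P(g))<\eta$ and $m(S(f)\setminus S(g))<\eta$ is not Haar null.

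In particular, if one map in $\mathcal U$ has positive metric entropy, then the maps in $\mathcal U$ with positive metric entropy do not form a Haar null set.
\end{theorem}

By \cite{BT}, the last assertion applies to every open set of area-preserving $C^\infty$ diffeomorphisms containing a map with an elliptic periodic point. The method also treats explicit maps whose own exponents are not known in advance. Let $f_K(x,y)=(2x-y+K\sin2\pi x,\,x)$ be the standard map of $\R^2/\mathbb Z^2$.

\begin{theorem}[Standard maps]\label{std}
Fix $\kappa\ge1$. On the symplectic torus of dimension $2\kappa$ take $f=f_K\times f_{K^2}\times\dots\times f_{K^\kappa}$ and $T=\lceil K\rceil$. For $1\le i\le\kappa$,
\[ \lim_{K\to\infty}\E\int\Big|\frac{\lambda_i(f_\omega,\cdot)}{\log K}-(\kappa+1-i)\Big|\,dm=0 . \]
Thus, with probability tending to one, $f_\omega$ has simple spectrum and no zero exponent on a set of volume $1-o(1)$. For $\kappa=1$, $h_m(f_\omega)/\log K\to1$ in probability.
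\end{theorem}

All three theorems come from one estimate. Put
\[ L_p(f,n)=\frac1n\int\log\|\wedge^pDf^n\|\,dm,\qquad L_p(f)=\int(\lambda_1+\dots+\lambda_p)(f,\cdot)\,dm . \]

\begin{theorem}[Finite-time criterion]\label{rate}
There are $C$ and $T_0$, depending only on $M$ and $r$, with the following property. Let $f\in\cD^2$, $T\ge T_0$ and $1\le\Gamma\le T$. Suppose that the first and second derivatives of all the maps $f_\omega^{\pm1}$ are bounded by $e^\Gamma$, and put $\tau=\lceil T/\Gamma\rceil$. Then for every $p$ and every power of two $N\ge2$,
\[ 0\le\E\big[L_p(f_\omega,N\tau)-L_p(f_\omega)\big]\le\frac{C\,\Gamma}{\sqrt{\log N}} . \]
\end{theorem}

The perturbed maps are smooth, so KAM theory applies to them, and elliptic islands such as those of \cite{Du} are not excluded. We do not prove persistence under \emph{all} small perturbations, nor a Baire generic statement, and we do not treat flows.

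As in the multiscale analysis of quasiperiodic cocycles \cite{GS}, one has to show that consecutive long products of derivatives do not cancel. If an orbit segment meets some bump exactly once, the bump inserts a random matrix between the past and the future, and cancellation at that time is unlikely. The use of isolated points of an orbit to get independent parameters is familiar from the work of Kaloshin and Hunt \cite{KH}. Random compositions of bumps of different radii are also used, for $C^1$-generic ergodicity, in \cite{X1}.

The main difficulty is to find such isolated times. Smooth bumps of small radius are very weak, so on a segment of length $n$ the isolation must hold at a distance $e^{-o(n)}$. It must also be proved without knowing that the segment is hyperbolic. We play two facts against each other. First, a segment which nearly closes up is unlikely to meet any bump just once, so at a coarser scale it repeats each of its points many times. Second, a short stretch of expansion after an isolated time amplifies the noise and produces many points which are new at that coarser scale. An induction on the length of nearly closed segments then shows that they contain few such stretches.

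\subsection{Outline}
Section \ref{sec:prel} constructs the perturbation. Section \ref{sec:iso} produces isolated times and is the core of the paper. Theorem \ref{rate} is proved in Section \ref{sec:rate}, and the other theorems are deduced from it in Section \ref{sec:apps}.

\section{Preliminaries}\label{sec:prel}

\subsection{Lyapunov exponents}
Fix a Riemannian metric whose volume is proportional to $m$. Fix finitely many charts $U_\alpha$ in which the given form is standard, and compact sets $V_\alpha\subset U_\alpha$ whose interiors cover $M$. In these charts, derivatives of elements of $\cD^1$ lie in $G=\mathrm{SL}(d,\R)$ or $G=\mathrm{Sp}(d,\R)$. We write $\mathfrak g$ for the Lie algebra of $G$. Until the end of Section \ref{sec:rate}, the positive constants $C$ and $c$ depend only on $r$, on $M$, and on the choices fixed in this section.

Since determinants equal one, $0\le\log\|\wedge^pDf^n\|\le p\log\|Df^n\|$. Put $\lambda^{(p)}=\lambda_1+\dots+\lambda_p$. By the theorems of Kingman and Oseledets, $\frac1n\log\|\wedge^pDf^n\|\to\lambda^{(p)}(f,\cdot)$ almost everywhere and in $L^1$, and
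\begin{equation}\label{king}
\lambda^{(p)}(f,\cdot)\le E_f\big(\tfrac1n\log\|\wedge^pDf^n\|\big)\qquad\text{for all }n\ge1 .
\end{equation}
Pesin's formula \cite{Pe} states that $h_m(f)=\int\sum_i\max(\lambda_i,0)\,dm$ for $f\in\cD^2$.

\subsection{The random perturbation}
For $(B,v)\in\mathfrak g\times\R^d$ choose a smooth vector field $X_{B,v}$ on $\R^d$, linear in $(B,v)$, which preserves the standard form, equals $Bx+v$ for $|x|\le3$, and vanishes for $|x|\ge4$. It is obtained by cutting off a Hamiltonian, or a primitive of the closed $(d-1)$-form dual to $Bx+v$.

For integers $j\ge T$ put
\[ \rho_j=e^{-j},\qquad \eps_j=\rho_j^{\,r+d+1+\log(j/T)},\qquad\delta_j=\eps_j\rho_j . \]
In each $V_\alpha$ choose at most $C\rho_j^{-d}$ points whose coordinate balls of radius $\rho_j$ cover $V_\alpha$. Such a point, with its chart, is a \emph{site} $\nu$ of level $j$. We write $B_\nu(k)$ for the coordinate ball of radius $k\rho_j$ around it.

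Let the variables $\omega_\nu$ be independent and uniformly distributed in the product of the closed unit balls of $\mathfrak g$ and $\R^d$, and let $\PP$ be their joint law. Let $g_\nu$ be the time-one map of $X_{\eps_j\omega_\nu}$, carried to $B_\nu(4)$ by the homothety of ratio $\rho_j$. Enumerate the sites by increasing level and set
\[ h_\omega=\lim_{l\to\infty}g_{\nu_1}\circ g_{\nu_2}\circ\dots\circ g_{\nu_l}. \]
The $C^k$-distance from $g_\nu^{\pm1}$ to the identity is at most $C_k\eps_j\rho_j^{1-k}$. The sum of these numbers over all sites is finite for every $k$, and is at most $Ce^{-2T}$ for $k=r$. Hence, for $T\geq T_0$, the limit exists in $\cD^\infty$, depends continuously on $\omega$, and $h_\omega^{\pm1}$ is within $e^{-T}$ of the identity in $C^r$. Note that $f$ itself is one of the maps $f_\omega$.

\begin{lemma}\label{noise}
Let $\nu$ be a site of level $j$, and fix all coordinates of $\omega$ except $\omega_\nu$.
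\begin{enumerate}
\item[(a)] If $f(x)\notin B_\nu(6)$, the germ of $f_\omega$ at $x$ does not depend on $\omega_\nu$.
\item[(b)] If $f(x)\in B_\nu(1)$ and $\delta=\delta_j$, then $f_\omega(x)$ lies in a fixed ball of radius $C\delta$ and has density at most $C\delta^{-d}$. The matrix $Dh_\omega(f(x))$, read in the chart of $\nu$, lies in a fixed compact subset of $G$. The pair $\big(f_\omega(x),Dh_\omega(f(x))\big)$ has density at most $\delta^{-C}$ with respect to the product of $m$ and Haar measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h_\omega=h'\circ g_\nu\circ h''$. The factors of $h''$ have level at least $j$, so $h''$ moves points by at most $C\rho_j^2$. This proves (a).

In case (b), the point $h''(f(x))$ lies in $B_\nu(2)$. There, in rescaled coordinates, $g_\nu$ is the affine map $\xi\mapsto e^B\xi+\int_0^1e^{tB}v\,dt$, where $(B,v)=\eps_j\omega_\nu$. The matrix $e^B$ has density at most $C\eps_j^{-\dim G}$. Given $B$, the image of our point is uniformly distributed in an ellipsoid with axes comparable to $\delta$, contained in a fixed ball of radius $C\delta$. Finally, $h'$ and $h''$ preserve the form and are $C^1$-close to the identity, and Haar measure is bi-invariant.
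\end{proof}

\subsection{Products of matrices}

\begin{lemma}\label{minor}
For each compact $\mathcal K\subset G$ there are $C,c>0$ such that, for all $A,B\in G$, all $p$ and all $\eta>0$, the set of $\gamma\in\mathcal K$ with
\[ \|\wedge^p(A\gamma B)\|\le\eta\,\|\wedge^pA\|\,\|\wedge^pB\| \]
has Haar measure at most $C\eta^c$.
\end{lemma}

\begin{proof}
With the coordinates suitably ordered, the Cartan decomposition gives $A=k_1A'k_2$ and $B=k_3B'k_4$, where $k_i\in G\cap\mathrm O(d)$ and $A',B'$ are diagonal with positive nonincreasing entries. The left side is then at least $\|\wedge^pA\|\|\wedge^pB\|\,|\phi(k_2\gamma k_3)|$, where $\phi$ is the leading $p\times p$ minor. The function $\phi$ is real analytic and not identically zero on the connected group $G$. So, inside any compact set, $\{|\phi|\le\eta\}$ has measure at most $C\eta^c$.
\end{proof}

\section{Isolated times along expanding orbits}\label{sec:iso}

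Assume the hypotheses of Theorem \ref{rate}, and let $N$ be a power of two which is large in terms of $M$ and $r$. We study the orbit $x_t=f_\omega^t(x)$ for $0\le t\le n:=N^2\tau$, where $(\omega,x)$ has law $\PP\times m$. Since $f_\omega$ preserves $m$, the pair $(\omega,x_a)$ has this same law for each $a$. Intervals of times consist of integers. Put
\[ \varphi_p(a,b)=\log\|\wedge^pDf_\omega^{b-a}(x_a)\|,\qquad\bar L_p(t)=\E L_p(f_\omega,t). \]

\subsection{Choice of scales}
Let $\theta=(\log N)^{-1/2}$, and let $R$ be the least power of two with $R\ge e^{1/\theta}$. The numbers $\bar L_1(R^i\tau)\in[0,\Gamma]$ are nonincreasing in $i$, and at least $c/\theta$ values $i\geq1$ satisfy $R^{i+1}\le\sqrt N$. So we can fix $q=R^i\tau$, with $i\ge1$, such that
\begin{equation}\label{stable}
w:=Rq\le\sqrt N\,\tau,\qquad\bar L_1(q)-\bar L_1(w)\le C\theta\Gamma .
\end{equation}
Note that $w$ divides $N\tau$. A \emph{window} is an interval $[z,z+w)\subset[0,n)$ with $z\in w\mathbb Z$.

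Distances are measured on the logarithmic scales
\[ s_i=\theta^{-2-3i}\,\Gamma q\quad(0\le i\le\mu+3),\qquad\mu=\lceil5\log_2(1/\theta)\rceil,\qquad s_*=s_{\mu+2}. \]
Since $\log^2(1/\theta)=o(1/\theta)$, we have
\begin{equation}\label{range}
RT\le s_0,\qquad s_{\mu+3}\le\sqrt R\,\Gamma q .
\end{equation}

\begin{definition}
A time $t\in I$ is \emph{$s$-isolated in $I$} if $\dist(x_t,x_{t'})>e^{-s}$ for every other $t'\in I$. A time is \emph{isolated} if it is $s_*$-isolated in $[0,n]$. An event is \emph{negligible} if its probability is at most $e^{-s_0/4}$.
\end{definition}

\subsection{Resampling}

\begin{lemma}\label{resample}
Fix $a\le t<b$ and $s=s_i$ with $i\le\mu+2$. Let $\mathcal E$ be a Borel property of the points $x_a,\dots,x_b$ and of the derivatives of $f_\omega$ at $x_a,\dots,x_{b-1}$. The probability that $\mathcal E$ holds and $t$ is $s$-isolated in $[a,b)$ is at most the supremum of the probabilities of $\mathcal E$ in models of the following kind:
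\begin{itemize}
\item the point $x_a$ and a map $g$ among the $f_\omega$ are fixed;
\item at every step other than $t$, the orbit and the derivative are those of $g$;
\item at step $t$, the pair $\big(x_{t+1},Dh_\omega(f(x_t))\big)$ has a law as in Lemma \ref{noise}(b), with $\delta\ge\exp(-C\theta^{-2}s)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $j=\lceil2s\rceil$. By \eqref{stable} and \eqref{range}, $T\le j\le NT$, which gives the bound on $\delta=\delta_j$. Use $(\omega,x_a)$ as the underlying variables. For a site $\nu$ of level $j$, let $\mathcal F_\nu$ be the event that $\nu$ is the first site of this level with $f(x_t)\in B_\nu(1)$, and that $f(x_{t'})\notin B_\nu(6)$ for $a\le t'<t$.

These events are disjoint. By Lemma \ref{noise}(a), changing $\omega_\nu$ preserves $\mathcal F_\nu$, and on $\mathcal F_\nu$ it does not change $x_a,\dots,x_t$. So we may condition on $\mathcal F_\nu$, on $x_a$ and on the other coordinates of $\omega$, and Lemma \ref{noise}(b) applies at $x_t$.

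If $f(x_t)\in B_\nu(1)$ and $f(x_{t'})\in B_\nu(6)$, then $\dist(x_t,x_{t'})\le Ce^\Gamma\rho_j\le e^{-s}$. Hence, when $t$ is $s$-isolated in $[a,b)$, some $\mathcal F_\nu$ occurs and no other step in $[a,b)$ involves $\omega_\nu$. Those steps agree with the map $g$ obtained by setting $\omega_\nu=0$.
\end{proof}

\begin{lemma}\label{F12}
For fixed $a\le t<b$, $i\le\mu+1$ and $p$, the following events are negligible:
\begin{enumerate}
\item[(F1)] $t$ is $s_i$-isolated in $[a,b)$ and $\dist(x_a,x_b)\le2e^{-s_{i+1}}$;
\item[(F2)] $t$ is $s_*$-isolated in $[a,b)$ and $\varphi_p(a,b)<\varphi_p(a,t)+\varphi_p(t,b)-s_{\mu+3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in a model of Lemma \ref{resample} and put $y=x_{t+1}$. Since $x_b=g^{b-t-1}(y)$ and $g$ preserves volume, (F1) has probability at most $C\delta^{-d}e^{-ds_{i+1}}$.

For (F2), the derivative from time $a$ to time $b$ is $A\gamma B$. Here $A=Dg^{b-t-1}(y)$ depends only on $y$, the matrix $B=Df(x_t)Dg^{t-a}(x_a)$ is fixed, and $\gamma=Dh_\omega(f(x_t))$. The numbers $\log\|\wedge^pA\|$ and $\log\|\wedge^pB\|$ differ from $\varphi_p(t,b)$ and $\varphi_p(a,t)$ by at most $C\Gamma$. Applying Lemma \ref{minor} for each $y$ bounds the probability by $C\delta^{-C}\exp(-cs_{\mu+3}+C\Gamma)$.

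Both bounds are less than $e^{-s_0}$, because consecutive scales have ratio $\theta^{-3}$.
\end{proof}

\subsection{Hyperbolic times}
Let $0\le z<n$, and let $z^+$ be the first multiple of $w$ greater than $z$. Write $z=z_0<z_1<\dots<z_\ell=z^+$, where $z_1,\dots,z_\ell$ are the multiples of $q$ in $(z,z^+]$. Define
\[ \psi_l=\tfrac12\varphi_1(z_{l-1},z_l)+\theta\Gamma q,\qquad\Sigma(z)=\varphi_1(z,z^+)-\sum_{l=1}^\ell\psi_l,\qquad H=\theta\Gamma w . \]
For a coordinate vector $e$ of a chart with $x_z\in V_\alpha$, put
\[ S_l=\log\frac{|Df_\omega^{z_l-z}(x_z)e|}{|e|}-\sum_{i=1}^l\psi_i\qquad(0\le l\le\ell). \]
Call $k$ a \emph{record} for $e$ if $S_k\ge S_l$ for all $l\le k$.

\begin{definition}
A time $b$ is \emph{hyperbolic for $z$} if $z_{k-1}<b\le z_k$, where $k\ge R^{2/3}$ is a record for some coordinate vector. A time $t<n-1$ is \emph{expanding} if $\Sigma(t+1)\ge H$. A window $[z,z+w)$ is \emph{hyperbolic} if $\Sigma(z)\ge3H$.
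\end{definition}

The following is a form of Pliss's lemma.

\begin{lemma}\label{pliss}
If $\Sigma(z)\ge H$, at least $\theta w/2$ times in $(z,z^+)$ are hyperbolic for $z$. If $\Sigma(z)\ge3H$, at least $\theta w/2$ such times are also expanding.
\end{lemma}

\begin{proof}
Choose $e$ with $S_\ell\ge\Sigma(z)-C$. We have $S_0=0$. The running maximum of $S$ grows only at records, and by at most $\Gamma q$ each time. So at least $\theta R-2$ records occur before $S$ first reaches $H-C$, and at least $\theta R/2$ of these have index $k\ge R^{2/3}$. Each provides $q$ hyperbolic times.

If $\Sigma(z)\ge3H$, these records satisfy $\Sigma(z_k)\ge S_\ell-S_k\ge2H-C$. For $z_{k-1}<b\le z_k$ we have $|\Sigma(b+1)-\Sigma(z_k)|\le C\Gamma q$, and $H=\theta R\,\Gamma q$. Hence $b$ is expanding.
\end{proof}

The next lemma says that volume is spread out at a record. We postpone its proof to Section \ref{ssec:volume}.

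\begin{lemma}\label{volume}
Fix a map $g$ among the $f_\omega$, a time $z$, a coordinate vector $e$ of a chart $U_\alpha$, and an index $k\ge R^{2/3}$. Put $u=z_k-z$. Let $Y$ be the set of $y\in V_\alpha$ such that $k$ is a record for $e$ along the $g$-orbit with $x_z=y$. Let $\eta>0$.
\begin{enumerate}
\item[(a)] If $y'\in M$ and $\mathcal B$ is a ball of radius $\delta\ge\exp(-\sqrt R\,\Gamma q)$, then
\[ m\{y\in Y\cap\mathcal B:\dist(g^uy,y')\le\eta\}\le e^{C\Gamma q}\,\eta\,\delta^d . \]
\item[(b)] If $2q/\theta\le\Delta\le u$, then
\[ m\{y\in Y:\dist(g^uy,g^{u-\Delta}y)\le\eta\}\le e^{C\Gamma q}\,\eta . \]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{F34}
For fixed values of the times involved, the following events are negligible:
\begin{enumerate}
\item[(F3)] $z\le a<b$, the time $b$ is hyperbolic for $z$, and $\dist(x_a,x_b)\le e^{-s_0}$;
\item[(F4)] $t$ is $s_*$-isolated in $[a,(t+1)^+)$, the time $b$ is hyperbolic for $t+1$, and $\dist(x_a,x_b)\le e^{-s_0}$.
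\end{enumerate}
\end{lemma}

\begin{proof}
There are boundedly many coordinate vectors, so fix one. Let $k$ be the index with $z_{k-1}<b\le z_k$, and recall that $s_0=\theta^{-2}\Gamma q$.

In (F3) we have $\dist(x_{z_k-(b-a)},x_{z_k})\le e^{\Gamma q-s_0}$. Let $\Delta$ be the least multiple of $b-a$ with $\Delta\ge2q/\theta$. Either $\Delta=b-a$ or $\Delta\le4q/\theta$, so in both cases $\Delta\le z_k-z$. In the second case, iterating backwards and using the triangle inequality costs a factor at most $\Delta e^{\Gamma\Delta}$. In both cases, therefore, $\dist(x_{z_k-\Delta},x_{z_k})\le e^{-s_0/2}$. Now apply Lemma \ref{volume}(b) for each $\omega$.

For (F4), put $z=t+1$ and apply Lemma \ref{resample} on $[a,z^+)$. The point $y=x_z$ has density at most $C\delta^{-d}$ in a ball of radius $C\delta$, and $\delta\ge e^{-s_{\mu+3}}\ge\exp(-\sqrt R\,\Gamma q)$. The event requires that $y\in Y$ and that $g^uy$ be within $e^{\Gamma q-s_0}$ of the fixed point $y'=g^{z_k-b}(x_a)$. By Lemma \ref{volume}(a) this has probability at most $e^{C\Gamma q-s_0}$.
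\end{proof}

Observe that (F4) turns isolation at the fine scale $s_*$ into separation at the coarse scale $s_0$. This recovers the precision lost in (F1).

\subsection{Proof of Lemma \ref{volume}}\label{ssec:volume}
The argument is a finite-time version of the construction of invariant curves in \cite{BC,CP}. Let $y\in Y$, and let $v_0$ be a multiple of $e$ such that the vectors $v_l=Dg^{z_l-z}(y)v_0$ satisfy $|v_k|=1$. Since $k$ is a record,
\[ |v_l|\le\beta_l:=\exp\Big(-\sum_{l<i\le k}\psi_i\Big)\le e^{-\theta\Gamma q(k-l)} . \]
Consider the straight line $\gamma_0(\xi)=y+\xi v_0$ in the chart, and its images $\gamma_l=g^{z_l-z}\circ\gamma_0$.

For $l\ge1$ use normal coordinates at $\gamma_l(0)$. For $l=0$ use the chart, changed by an affine map so that it is centered and isometric at $y$. In these coordinates the maps $F_l=g^{z_l-z_{l-1}}$ fix the origin. For some $Q=e^{C\Gamma q}$ they are defined on the ball of radius $1/Q$ and satisfy $\|D^2F_l\|\le Q$. Put $A_l=DF_l(0)$, so that $1\le\|A_l\|\le e^{2\psi_l-2}$. We claim that
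\begin{equation}\label{curve}
|\gamma_l'(\xi)-v_l|\le Q|\xi|\beta_l^2\qquad\text{for }|\xi|\le\xi_0:=\frac1{10Q},\quad0\le l\le k .
\end{equation}
This is clear for $l=0$. If it holds for all $i<l$, then $|\gamma_i'(\xi)|\le2\beta_i$ and $|\gamma_i(\xi)|\le2|\xi|\beta_i$ for those $i$. Write
\[ \gamma_l'-v_l=\sum_{i=1}^lA_l\cdots A_{i+1}\big(DF_i(\gamma_{i-1})-A_i\big)\gamma_{i-1}' . \]
The $i$-th term has norm at most
\[ 4Q|\xi|\,\|A_l\cdots A_{i+1}\|\,\beta_{i-1}^2\le4Q|\xi|\,\beta_l^2\,e^{-2(l-i+1)} . \]
Summing over $i$ proves \eqref{curve}. In particular $\dist(\gamma_k(\xi),\gamma_k(\xi'))\ge\frac12|\xi-\xi'|$ on $[-\xi_0,\xi_0]$.

It follows that the parameters $\xi$ with $\dist(\gamma_k(\xi),y')\le\eta$ form a set of diameter at most $4\eta$. In case (b), let $l$ be the largest index with $z_l\le z_k-\Delta$. Then $k-l\ge2/\theta$, so the curve $g^{u-\Delta}\circ\gamma_0$ has speed at most $3e^{\Gamma q}\beta_l\le\frac14$. The parameters satisfying the inequality in (b) thus form a set of diameter at most $8\eta$.

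In both cases, every $y\in Y$ is the center of a segment in direction $e$ on which the relevant inequality holds on a proportion at most $CQ\eta$. The segment has length at most $C\exp(-\theta R^{2/3}\Gamma q)$, which is less than $\delta$ in case (a). On each line in direction $e$, cover $Y\cap\mathcal B$, respectively $Y$, by a subfamily of these segments with bounded overlap. In case (a) they lie in the $\delta$-neighborhood of $\mathcal B$. Fubini's theorem finishes the proof.\qed

\subsection{Loops}
Let $\mathcal G$ be the event that none of (F1)--(F4) occurs, for any indices and any times in $[0,n]$. There are at most $(N^2T)^C$ cases, and $s_0\ge RT$. Therefore
\begin{equation}\label{good}
(\PP\times m)(\mathcal G)\ge1-\theta .
\end{equation}
The main result of this section is a deterministic statement about orbits in $\mathcal G$.

\begin{proposition}\label{iso}
On $\mathcal G$, at most $C\theta n/w$ hyperbolic windows contain no isolated time.
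\end{proposition}

\begin{proof}
A \emph{loop} is an interval $[a,b]\subseteq[0,n]$ with $a<b$ and $\dist(x_a,x_b)\le e^{-s_*}$. Its length is $b-a$. A set of times is \emph{separated} if the corresponding points are at mutual distances greater than $e^{-s_0}$.

\smallskip
\emph{Step 1. A separated subset of a loop $[a,b]$ has at most $\theta^5(b-a)$ elements.}

We first show, for $0\le i\le\mu$, that if $a'<b'$ and $\dist(x_{a'},x_{b'})\le2e^{-s_{i+1}}$, then at least $2^i$ times $t\in[a',b')$ satisfy
\[ \dist(x_t,x_{a'})\le\sum_{l=1}^ie^{-s_l}. \]
For $i=0$ take $t=a'$. For $i\ge1$, the time $a'$ is not $s_i$-isolated in $[a',b')$, since (F1) does not occur. So there is $t\in(a',b')$ with $\dist(x_{a'},x_t)\le e^{-s_i}$, and then $\dist(x_t,x_{b'})\le2e^{-s_i}$. Apply the induction hypothesis to the pairs $(a',t)$ and $(t,b')$.

Now let $t\in[a,b)$. By (F1) again, another time $t'\in[a,b)$ satisfies $\dist(x_t,x_{t'})\le e^{-s_{\mu+1}}$. The preceding claim, applied to $t$ and $t'$, gives $2^\mu$ times in $[a,b)$ whose points are within $Ce^{-s_1}$ of $x_t$. The same holds for $t=b$, because it holds for $t=a$. As $Ce^{-s_1}<\frac12e^{-s_0}$, these sets of times are disjoint when $t$ ranges over a separated set. Since $2^\mu\ge\theta^{-5}$, Step 1 follows.

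\smallskip
Call a loop \emph{short} if its length is at most $w_0:=\lceil\theta^{-2}\rceil w$. Let $\mathcal X$ be the set of expanding times which lie in no short loop.

\smallskip
\emph{Step 2. Each hyperbolic window contains at least $\theta w/4$ elements of $\mathcal X$.}

By Lemma \ref{pliss} and (F3), the window contains a separated set of at least $\theta w/2$ expanding times. The short loops which meet the window lie in an interval of length $3w_0$. Every finite family of intervals has a subfamily with the same union and overlap at most two. By Step 1, the short loops therefore contain at most $6\theta^5w_0\le12\theta^3w$ elements of the separated set.

\smallskip
\emph{Step 3. Every loop $[a,b]$ satisfies $\#(\mathcal X\cap(a,b])\le C\theta^2(b-a)$.}

Let $\vartheta_k$ be the largest value of $\#(\mathcal X\cap(a,b])/(b-a)$ over loops of length at most $2^kw_0$, or zero if there are none. By the definition of $\mathcal X$, we have $\vartheta_0=0$. Consider a loop with $2^kw_0<b-a\le2^{k+1}w_0$. Split $(a,b]$ into two intervals with at most $2^kw_0$ elements each, and let $I$ be either of them.

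First consider the times which are right endpoints of loops contained in $I$. Take the last of them, $b'$, and a loop $[a',b']\subseteq I$. Remove $(a',b']$ and repeat with the times at most $a'$. This covers all such times by disjoint intervals in which $\mathcal X$ has density at most $\vartheta_k$. So at most $\vartheta_k\#I$ of them belong to $\mathcal X$.

Let $\sigma$ be the number of remaining elements of $\mathcal X\cap I$. Such an element $t$ does not end a loop in $I$ and does not begin a short loop. Hence it is $s_*$-isolated in $[\min I,(t+1)^+)$. By (F3) and (F4), if $t'$ is hyperbolic for $t+1$, then $x_{t'}$ is at distance greater than $e^{-s_0}$ from the points at all times in $[\min I,t')$.

We can select at least $(\sigma-2w)/(2w)$ of these elements $t$, at distance at least $2w$ from each other and from $\max I$. By Lemma \ref{pliss}, each provides $\theta w/2$ hyperbolic times in $(t+1,t+w]$. Together these form a separated subset of $[a,b]$. Step 1 gives $\theta(\sigma-2w)/4\le\theta^5(b-a)$, that is,
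\[ \sigma\le2w+4\theta^4(b-a). \]
Adding the contributions of the two intervals $I$, we obtain
\[ \vartheta_{k+1}\le\vartheta_k+4\cdot2^{-k}\theta^2+8\theta^4 . \]
Since $n/w\le N^2$, only $C\log N=C\theta^{-2}$ values of $k$ are needed. This proves Step 3.

\smallskip
\emph{Step 4.} By Step 3, a loop $[a,b]$ contains at most $C\theta^2(b-a)$ elements of $\mathcal X$, the endpoint $a$ included, since short loops contain none. Passing to a subfamily with overlap at most two, we see that the union of all loops contains at most $C\theta^2n$ elements of $\mathcal X$. A window with no isolated time lies in this union. The proposition now follows from Step 2.
\end{proof}

\section{Proof of Theorem \ref{rate}}\label{sec:rate}

The left inequality follows from \eqref{king}. For the right one we may assume that $N$ is large, because $0\le\bar L_p\le p\Gamma$. We will show that
\begin{equation}\label{step}
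\bar L_p(N\tau)-\bar L_p(N^2\tau)\le\frac{C\Gamma}{\sqrt{\log N}} .
\end{equation}
Applying this to $N,N^2,N^4,\dots$ and summing the resulting geometric series gives the theorem.

Keep the notation of Section \ref{sec:iso}, and write $\varphi_p(J)=\varphi_p(a,b)$ for an interval $J$ with endpoints $a,b$. Suppose that $\mathcal G$ occurs. In each window containing an isolated time, choose one and call it a \emph{cut}. Call the other windows \emph{uncut}. The cuts divide $[0,n]$ into pieces $J$. Since (F2) does not occur, we can split off these pieces one at a time from the left. With \eqref{range} this gives
\begin{equation}\label{cuts}
\sum_J\varphi_p(J)\le\varphi_p(0,n)+\frac nw\,s_{\mu+3}\le\varphi_p(0,n)+\theta\Gamma n .
\end{equation}

Next divide $[0,n]$ into $N$ intervals $I$ of length $N\tau$. By subadditivity, $\sum_I\varphi_p(I)$ is at most the sum of $\varphi_p$ over the common refinement of the two subdivisions. At most $N$ pieces $J$ are divided in this refinement, and only at endpoints of windows. Each piece consists of whole uncut windows and at most two parts of other windows. As $0\le\varphi_p\le p\varphi_1$, it follows that
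\begin{equation}\label{refine}
\sum_I\varphi_p(I)\le\sum_J\varphi_p(J)+p\sum_{W\text{ uncut}}\varphi_1(W)+2p\Gamma wN .
\end{equation}
The last term is at most $C\theta\Gamma n$, by \eqref{stable}. By Proposition \ref{iso}, so is the contribution of the uncut hyperbolic windows.

For a window $W$, let $\chi(W)$ be the sum of $\varphi_1$ over its $R$ consecutive subintervals of length $q$. We always have $\chi(W)\ge\varphi_1(W)$. If $W$ is not hyperbolic, then $\varphi_1(W)<\frac12\chi(W)+4\theta\Gamma w$, or equivalently
\[ \varphi_1(W)<\big(\chi(W)-\varphi_1(W)\big)+8\theta\Gamma w . \]
Combining this with \eqref{cuts} and \eqref{refine}, we find that on $\mathcal G$
\[ \sum_I\varphi_p(I)\le\varphi_p(0,n)+p\sum_{W}\big(\chi(W)-\varphi_1(W)\big)+C\theta\Gamma n , \]
where the sum on the right is over all windows. The expectation of that sum is $n(\bar L_1(q)-\bar L_1(w))\le C\theta\Gamma n$. Outside $\mathcal G$, the left side is at most $p\Gamma n$ and the right side is nonnegative. Taking expectations and using \eqref{good} proves \eqref{step}.\qed

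\section{Proof of Theorems \ref{pers}, \ref{abund} and \ref{std}}\label{sec:apps}

Orbits of $f_\omega$ follow those of $f$ for a time which is a small multiple of $T$, whereas Theorem \ref{rate} needs a large multiple. The next lemma fills the gap. It is an elementary case of the avalanche principle of \cite{GS}.

\begin{lemma}\label{bridge}
Let $f\in\cD^2$, and let $g_T\in\cD^1$ be at $C^1$-distance $O(e^{-T})$ from $f$. Put $\ell=\lfloor\alpha T\rfloor$, where $\alpha>0$ is small enough in terms of $f$. Then $L_p(g_T,k\ell)\to L_p(f)$ as $T\to\infty$, for every fixed $k\ge1$.
\end{lemma}

\begin{proof}
Put $A_i(x)=Dg_T^\ell(g_T^{i\ell}x)$, and consider the three functions
\[ \tfrac1\ell\log\|\wedge^pA_i\|,\qquad\tfrac1\ell\log\|\wedge^pA_{i+1}\|,\qquad\tfrac1{2\ell}\log\|\wedge^p(A_{i+1}A_i)\| . \]
Up to time $2\ell$, the orbits of $f$ and $g_T$, and the exterior powers of their derivatives, differ by $O(e^{-T/2})$. So for $i=0$ the three functions converge in measure to $\lambda^{(p)}(f,\cdot)$. Since $g_T$ preserves $m$, their differences tend to zero in measure for every $i$. By induction, all three converge in measure to $\lambda^{(p)}(f,\cdot)$ for every $i$. Passing to subsequences, we may assume convergence almost everywhere. It suffices to show that, at a point $x$ of convergence,
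\begin{equation}\label{aval}
\frac1{k\ell}\log\|\wedge^p(A_{k-1}\cdots A_0)\|\longrightarrow\lambda^{(p)}(f,x).
\end{equation}

Suppose that $\lambda_p(f,x)>\lambda_{p+1}(f,x)$. Then $\wedge^pA_i/\|\wedge^pA_i\|$ equals a rank one map $u_iv_i^*$, with unit vectors $u_i,v_i$, up to an error exponentially small in $\ell$. The convergence of the third function gives $|\langle v_{i+1},u_i\rangle|=e^{-o(\ell)}$. Expanding the product of the $k$ factors proves \eqref{aval} for such $p$.

For $p=0$ and $p=d$, \eqref{aval} is trivial. Between consecutive indices already treated, its left side is concave in $p$ and its right side is affine. This gives the lower bound for the remaining $p$. The upper bound follows from submultiplicativity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pers}]
We prove slightly more. The conclusions hold with $g=h_\omega\circ f'$ in place of $f_\omega$, uniformly over $f'\in\cD^2$ within $e^{-T}$ of $f$ in $C^2$.

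Fix $\Gamma$ valid for all these maps, and take $\alpha\le1/\Gamma$ in Lemma \ref{bridge}, so that $\ell\le\tau$. Fix a power of two $N$. The integer $k=\lceil N\tau/\ell\rceil$ stays bounded as $T\to\infty$, and
\[ |L_p(g,N\tau)-L_p(g,k\ell)|\le C\Gamma/N . \]
Lemma \ref{bridge} holds for every sequence $g_T$, hence uniformly in $\omega$ and $f'$. Together with Theorem \ref{rate}, applied to $f'$, it gives
\[ \liminf_{T\to\infty}\,\inf_{f'}\,\E L_p(g)\ge L_p(f)-\frac{C\Gamma}{\sqrt{\log N}} . \]
Since $N$ is arbitrary, the last term can be dropped.

Let $\eta>0$. Choose $t$ so that $\frac1t\log\|\wedge^pDf^t\|$ is within $\eta/2$ of $\lambda^{(p)}(f,\cdot)$ in $L^1$. For large $T$, the function $\frac1t\log\|\wedge^pDg^t\|$ is within $\eta$ of it. By \eqref{king}, the positive part of $\lambda^{(p)}(g,\cdot)-E_g\lambda^{(p)}(f,\cdot)$ has integral at most $\eta$. Hence
\[ \int\big|\lambda^{(p)}(g,\cdot)-E_g\lambda^{(p)}(f,\cdot)\big|\,dm\le2\eta+L_p(f)-L_p(g). \]
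Taking expectations, and differences in $p$, proves the first assertion and (a).

For (b), let $\phi_g$ be one of the nonnegative functions $\lambda_1(g,\cdot)$ or $\lambda_i(g,\cdot)-\lambda_{i+1}(g,\cdot)$. The set $Z=\{\phi_g=0\}$ is $g$-invariant, so
\[ \int_Z\phi_f\,dm=\int_Z(E_g\phi_f-\phi_g)\,dm\longrightarrow0 \]
in mean. Since $\phi_f$ is fixed, $m(Z\cap\{\phi_f>0\})\to0$ in probability.

Part (c) follows from Pesin's formula. In the symplectic case $h_m=L_{d/2}$, and in the ergodic case $E_g\lambda_i(f,\cdot)$ is the constant $\lambda_i(f,\cdot)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abund}]
Let $\mathcal Z$ be the set in the statement. It is Borel, since the exponents are jointly Borel in the map and the point. Choose a finite $r$ with $2\le r\le k$ such that $\mathcal U$ contains a $C^r$-neighborhood of $f$ in $\cD^k$. By the uniform statement just proved, we can fix $T$ and a neighborhood $\mathcal V$ of $f$ such that $\PP(h_\omega\circ f'\in\mathcal Z)\ge\frac12$ for all $f'\in\mathcal V$.

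Let $\mathbb Q$ be any Borel probability measure on $\cD^k$, and let $g_0$ be in its support. The set of $g$ with $gg_0^{-1}f\in\mathcal V$ has positive $\mathbb Q$-measure. By Fubini's theorem, there is $\omega$ with
\[ \mathbb Q\big(h_\omega^{-1}\mathcal Zf^{-1}g_0\big)=\mathbb Q\{g:h_\omega gg_0^{-1}f\in\mathcal Z\}>0 . \]
So $\mathcal Z$ is not Haar null. For the last assertion, Pesin's formula shows that $h_m(g)>0$ exactly when $m(P(g))>0$, and it suffices to take $\eta<m(P(f))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{std}]
We may take $\Gamma=\kappa\log K+C$, so that $\tau\le CK/\log K$. Let $N$ be a power of two in $[\sqrt{\log K},2\sqrt{\log K}]$. Denote the coordinates of the $i$-th factor by $(\xi_i,\zeta_i)$. The matrix $Df$ is block diagonal, with blocks
\[ \begin{pmatrix}b_i&-1\\1&0\end{pmatrix},\qquad b_i=2+2\pi K^i\cos2\pi\xi_i . \]
Fix $p\le\kappa$, and put $\Pi=b_\kappa b_{\kappa-1}\cdots b_{\kappa-p+1}$ and $e_p=\kappa+(\kappa-1)+\dots+(\kappa-p+1)$. One diagonal entry of $\wedge^pDf$ equals $\Pi$. Every other entry is zero or, up to sign, a different product of at most $p$ distinct factors $b_i$. In particular
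\begin{equation}\label{upper}
\lambda^{(p)}(f_\omega,\cdot)\le e_p\log K+C .
\end{equation}

Let $A$ be a large constant, and let $X$ be the set where $|b_i|\ge AK^{i-1}$ for all $i$. Its complement has volume $O(1/K)$. On $X$ we have $|b_1|\ge A$ and $|b_{i+1}|\ge A|b_i|/9$, so every other entry has modulus at most $9|\Pi|/A$. Thus, on $X$ and for large $K$, the matrix $\Pi^{-1}\wedge^pDf_\omega$ is within $1/10$ of the orthogonal projection onto a fixed line. Such a matrix preserves the cone of half-angle $\pi/4$ around that line. On this cone it multiplies the modulus of the component along the line by at least $1/2$.

Consequently, if the first $N\tau$ points of the $f_\omega$-orbit of $x$ lie in $X$, then
\[ \log\|\wedge^pDf_\omega^{N\tau}(x)\|\ge\sum_{t<N\tau}\log\big(\tfrac12|\Pi(f_\omega^tx)|\big). \]
The other points $x$ have volume $O(N\tau/K)=o(1)$. At those points the left side is nonnegative and the right side is at most $CN\tau\log K$. Since $\int\log|b_i|\,dm\ge i\log K-C$, we get
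\[ L_p(f_\omega,N\tau)\ge(e_p-o(1))\log K \]
for every $\omega$. Theorem \ref{rate} then gives $\E L_p(f_\omega)\ge(e_p-o(1))\log K$. With \eqref{upper}, this shows that $\lambda^{(p)}(f_\omega,\cdot)/\log K\to e_p$ in $L^1(\PP\times m)$. Taking differences in $p$ proves the first assertion. The others follow from the symmetry of the symplectic spectrum and from Pesin's formula.
\end{proof}

\end{document}
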